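\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title[Return Times Beyond Duality]{Return Times Beyond Duality: The Full Range of Exponents, and Polynomial Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all $1<p,q<\infty$,
\[
\Bigl\| \sup_{\|g\|_q\le 1}\Bigl\| \sup_N\Bigl|\frac1N\sum_{m=1}^N f(x-m)g(y-m)\Bigr|\,\Bigr\|_{\ell^q_y}\Bigr\|_{\ell^p_x}\lesssim \|f\|_{p}.
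\]
Hence Bourgain's return times theorem holds for every pair of exponents $p,q>1$. The range known before was $1/p+1/q<3/2$. For $q=2$ and all $p>1$ we prove a variational inequality of the same kind, for both averages and Hilbert series, in which $g$ is sampled along an arbitrary integer polynomial. It contains the discrete quadratic Carleson inequality, and gives a return times theorem along polynomials beyond the range of duality.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Theorems of Carleson type can be read as saying that a typical translate of one function is a good weight for all other functions at once. Let $\gamma(m)=(m,m^2,\dots,m^d)$. Given $f$ on $\Z$ and $x\in\Z$, define operators on functions $g$ on $\Z^d$ by
\begin{align*}
A_N^xg(y)&=\frac1N\sum_{m=1}^N f(x-m)\,g(y-\gamma(m)),\\
H_N^xg(y)&=\sum_{0<|m|\le N} \frac{f(x-m)\,g(y-\gamma(m))}{m}.
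\end{align*}
With $e(t)=e^{2\pi i t}$, the norm of $H^x_N$ on $\ell^2(\Z^d)$ is
\begin{equation}\label{e:carl}
\sup_{\xi\in\TT^d}\Bigl|\sum_{0<|m|\le N} f(x-m)\frac{e(\xi_1m+\dots+\xi_dm^d)}{m}\Bigr| .
\end{equation}
For $d=1$ this is Carleson's operator \cite{C}, and in general it is the discrete analogue of Lie's \cite{L}. Pierce conjectured an $\ell^2$ bound for the phases $\xi_2m^2$. Krause and Lacey \cite{KL} proved it with a restricted supremum, Krause and Roos \cite{KR1,KR2} removed the restriction, and Krause \cite{K} treated all phases with $\xi_1=0$. The case with a linear term is raised in \cite{KR2,BJT}.

Ergodic theory asks for more than \eqref{e:carl}. One needs the norm of the \emph{maximal} operator $\sup_N|A_N^xg|$, and one needs it on $\ell^q$. Bourgain's return times theorem \cite[Appendix]{B} says that for a measure preserving system $(X,T)$ and $f\in L^p(X)$, almost every $x$ has this property: for every other system $(Y,S)$ and every $g\in L^q(Y)$, the averages
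\begin{equation}\label{e:rt}
\frac1N\sum_{m=1}^N f(T^mx)\,g(S^my)
\end{equation}
converge for almost every $y$. Here $1/p+1/q\le1$, a restriction that comes from H\"older's inequality. The statement is false for $p=q=1$, by Assani, Buczolich and Mauldin \cite{ABM}. Demeter, Lacey, Tao and Thiele \cite{DLTT} went beyond duality, to $p>1$ and $q\ge2$, by strengthening Carleson's theorem. Demeter \cite{D} reached $1/p+1/q<3/2$; see also \cite{NOT,OSTTW}. We know of no larger range in the literature, so the following has remained open.

\begin{question}
Does the return times theorem hold for all $p,q>1$?
\end{question}

We show that it does.

\begin{theorem}\label{t:A}
Let $d=1$. For all $1<p,q<\infty$,
\[
\Bigl\|\sup_{\|g\|_q\le1}\bigl\|\sup_N|A_N^xg|\,\bigr\|_{\ell^q(\Z)}\Bigr\|_{\ell^p_x(\Z)}\lesssim_{p,q}\|f\|_{\ell^p(\Z)}.
\]
\end{theorem}

The $\ell^2$ theory that we develop for this purpose works in every degree. Write $V^s$ for the $s$-variation in $N$.

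\begin{theorem}\label{t:B}
Let $d\ge1$, $1<p<\infty$ and $2<s<\infty$. For $T_N^x=A_N^x$ and for $T_N^x=H_N^x$,
\[
\Bigl\|\sup_{\|g\|_2\le1}\bigl\|V^s(T_N^xg)\bigr\|_{\ell^2(\Z^d)}\Bigr\|_{\ell^p_x(\Z)}\lesssim_{d,p,s}\|f\|_{\ell^p(\Z)}.
\]
\end{theorem}

This bounds \eqref{e:carl}, linear term included. With $f$ the indicator of a long interval, it also contains Bourgain's polynomial ergodic theorem on $L^2$. Below, a system is an invertible measure preserving map of a probability space.

\begin{cor}\label{c}
Let $(X,T)$ be a system and $f\in L^p(X)$, $p>1$. There is a set of full measure of $x\in X$ for which the following hold, for every system $(Y,S)$.
\begin{enumerate}
\item If $g\in L^q(Y)$ with $q>1$, then \eqref{e:rt} converges for almost every $y$.
\item If $g\in L^2(Y)$ and $P\in\Z[m]$, then for almost every $y$ both
\[
\frac1N\sum_{m=1}^Nf(T^mx)g(S^{P(m)}y)\quad\text{and}\quad\sum_{0<|m|\le N}\frac{f(T^mx)g(S^{P(m)}y)}m
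\]
converge.
\end{enumerate}
\end{cor}

We turn to the method. The earlier arguments use $L^q$ forms of Bourgain's multi-frequency inequality. These lose a power of the number of frequencies, which accounts for the exponent $3/2$. We use frequencies only on $\ell^2$, and approach $q=1$ by positivity.

Testing $A_N^x$ on two sets amounts to testing $f$ against a correlation sequence. Correlation sequences are closed under products. They are also good weights on $\ell^q$ for $q$ near $1$, by an inequality of Fefferman and Stein. In \S\ref{s:key} these two facts let us dominate $f$, against all tests, by a sum of correlation sequences of nearly the same mass. There is a small error for each interval on which a test is made. The role of the $\ell^2$ theory is to show that few intervals need to be tested.

The domination is inspired by dense model theorems \cite{RTTV}, and by decompositions into `spread' pieces \cite{KM,AFKLM}. In the $\ell^2$ theory, the selection of frequencies and the removal of one exceptional set for each follow the plan of Carleson \cite{C}, arranged as a chaining argument. The selection itself is a weak regularity argument as in \cite{FK}. The inequality of \S\ref{s:multi} descends from \cite[\S4]{B}, and from its weighted, variational and oscillatory forms in \cite{DLTT,NOT,KL}.

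We do not treat $q=1$. Nor do we obtain the full range of $q$ for Hilbert series, where positivity is absent, or for $d\ge2$, where we lack the Fefferman--Stein inequality.

\section{Preliminaries}

\subsection{Notation}
Intervals consist of integers. The dyadic interval of length $2^k$ containing $x$ is $I_k(x)$. For odd $L$, the interval $LI$ is concentric with $I$ and has length $L|I|$. Averages over finite sets are written $\E$. The centered maximal function is $\M$, and $\M_n$ is its restriction to radii at most $n$. We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $d$ and on the exponents in play.

The \emph{scale} $k\ge1$ is the range $2^{k-1}\le N\le2^k$. A \emph{block} $B=[k_-,k_+]$ is an interval of scales, and $N\sim B$ means $2^{k_--1}\le N\le 2^{k_+}$. We put
\[
V^r(a_N)=\sup_{N_0<N_1<\cdots}\Bigl(\sum_j|a_{N_{j+1}}-a_{N_j}|^r\Bigr)^{1/r},
\]
and write $V^r_B$ when $N\sim B$. This is subadditive under partitions of $B$. If the range of $N$ is cut into consecutive intervals $U_j$, with left endpoints $N_j$, then
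\begin{equation}\label{e:split}
V^r(a_N)\lesssim V^r(a_{N_j})+\Bigl(\sum_jV^r(a_N:N\in U_j)^r\Bigr)^{1/r}.
\end{equation}

On $\TT^d$ we use the metric given by $\rho(\xi)=\max_i\|\xi_i\|^{1/i}$, where $\|\cdot\|$ is the distance to $\Z$. The distance from $\xi$ to a set $\Theta$ is $\rho(\xi,\Theta)$. Note that $|e(\xi\cdot\gamma(m))-1|\lesssim|m|\rho(\xi)$. The operator with Fourier multiplier $Z$ is $Z(D)$. Fix a smooth even $\eta$ with $\one_{[-1/8,1/8]}\le\eta\le\one_{[-1/4,1/4]}$, and set $\eta_k(\xi)=\prod_i\eta(2^{ki}\|\xi_i\|)$.

Without the superscript $x$, our operators are the classical ones on $\Z$:
\[
A_N^\pm h(x)=\frac1N\sum_{m=1}^Nh(x\mp m),\qquad H_Nh(x)=\sum_{0<|m|\le N}\frac{h(x-m)}m .
\]
We write $T_N$ for either $A_N=A_N^+$ or $H_N$. The multiplier of $T^x_N$ is
\begin{equation}\label{e:M}
M_N(\xi)=T_N(fw_{x,\xi})(x),\qquad w_{x,\xi}(t)=e(-\xi\cdot\gamma(x-t)).
\end{equation}

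\subsection{Known Estimates}
For $r>2$ and $1<u<\infty$,
\begin{gather}
\|V^r(A^\pm_Nh)\|_u+\|V^r(H_Nh)\|_u\lesssim\|h\|_u,\label{e:var}\\
\bigl\|\sup_k|\eta_k(D)g|+V^r(\eta_k(D)g)\bigr\|_2\lesssim\|g\|_2.\label{e:var2}
\end{gather}
The first is the linear case of the main theorems of \cite{MST}. The second follows from \cite[Theorem 1.1]{JSW} and the sampling principle of \cite{MSW}.

We use two inequalities of Fefferman and Stein \cite{FS}. One is the boundedness of $\M$ on $\ell^u(\ell^2)$. The other is that for $1<a<\infty$ and every weight $\omega\ge0$,
\begin{equation}\label{e:FS}
\sum_{\Z}(\M_nh)^a\,\omega\lesssim_a\sum_\Z|h|^a\,\M_{4n}\omega .
\end{equation}
The radius $4n$ is what the Vitali covering proof gives.

The Rademacher--Menshov inequality \cite{LL} reads
\begin{equation}\label{e:RM}
V^2(a_j:0\le j\le2^k)\lesssim\sum_{l=0}^k\Bigl(\sum_{0\le i<2^l}|a_{(i+1)2^{k-l}}-a_{i2^{k-l}}|^2\Bigr)^{1/2}.
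\end{equation}

Finally we need Weyl's inequality in inverse form; see \cite[Proposition 4.3]{GT}. Let $R\geq 2$, and suppose $|\sum_{m\in U}e(\xi\cdot\gamma(m))|\ge N/R$ for an interval $U\subset[-2N,2N]$. Then
\begin{equation}\label{e:weyl}
\rho(\xi-\mathbf a/l)\le R^C/N\quad\text{for some }\mathbf a\in\Z^d\text{ and integer }1\le l\le R^C,
\end{equation}
where $C=C(d)$.

\subsection{Transference}
We deduce Corollary \ref{c} from the two theorems. For $x\in X$, consider the operators $A^x_N$ and $H_N^x$ with the weight $f(x-m)$ replaced by $f(T^mx)$. When $N\le N_0$, the operator norms in Theorems \ref{t:A} and \ref{t:B} are continuous functions of finitely many of these weights. By Calder\'on's transference principle \cite{Cal} they are bounded in $L^p(X)$, uniformly in $N_0$. So, for almost every $x$, the untruncated norms are finite for all $d$ and all rational $q>1$.

Fix such an $x$. A second transference gives the same maximal and variational inequalities for every measure preserving action of $\Z^d$. The variational inequality gives (2). In particular \eqref{e:rt} converges for bounded $g$, and then the maximal inequality gives (1).

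\subsection{A Localization Lemma}\label{s:loc}
Let $\N_Bf(x)$ be either the norm of $g\mapsto\sup_{N\sim B}|A_N^xg|$ on $\ell^q$, or the norm of $g\mapsto V^s_B(T_N^xg)$ on $\ell^2$. Write $\N f$ when all scales are present. This is sublinear in $f$, and subadditive and monotone in $B$.

Let $F\subset\Z$ be finite and $|f|\le\one_F$. Let $I_0$ be dyadic of length $2^K\ge2$, and let $0<\sigma\le1$. For $x\in I_0$, let $B(x)$ be the longest block $[k_-,K]$, possibly empty, such that
\begin{equation}\label{e:Bx}
|F\cap3I_k(x)|\le3\sigma2^k\qquad\text{for all }k\in B(x).
\end{equation}

\begin{lemma}\label{l:loc}
Let $p>1$ and $c>0$. If $\sum_{x\in I_0}\N_{B(x)}f(x)^p\lesssim\sigma^{1+c}|I_0|$ for all $I_0$ and $\sigma$, then $\|\N f\|_p\lesssim|F|^{1/p}$.
\end{lemma}

\begin{proof}
For $n\ge0$, let $\mathcal I_n$ consist of the maximal dyadic $I$ with $|I|\ge2$ and $|F\cap3I|>2^{-n-1}|3I|$. Their total length is $O(2^n|F|)$. Let $K_n(x)$ be the scale of the member of $\mathcal I_n$ containing $x$, or $0$ if there is none, and put $K_{-1}=0$. The blocks $(K_{n-1}(x),K_n(x)]$ exhaust the scales. The $n$th lies in the block $B(x)$ formed with $I_0\in\mathcal I_n$ and $\sigma=2^{-n}$. Hence $\|\N f\|_p\lesssim\sum_n(2^{-cn}|F|)^{1/p}$.
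\end{proof}

\subsection{A Technical Estimate}
We measure the cancellation of a sequence $h$ near an interval $I$ in two ways:
\[
\langle h\rangle_I=\frac1{|I|}\max_{U}\Bigl|\sum_Uh\Bigr|,\qquad [h]_I=\frac1{|I|}\max_{\{U_j\}}\Bigl(\sum_j\Bigl|\sum_{U_j}h\Bigr|^2\Bigr)^{1/2}.
\]
Here $U$ is a subinterval of $3I$, and the $U_j$ are disjoint subintervals of $3I$. Then
\begin{equation}\label{e:sizes}
[h]_I\le\frac1{|I|}\sum_{3I}|h|,\qquad[h]_I^2\le3\langle h\rangle_I\|h\|_\infty .
\end{equation}
Summation by parts gives $H_N=(A_N^+-A_N^-)+\sum_{m<N}(A_m^+-A_m^-)/(m+1)$. Therefore
\begin{equation}\label{e:abel}
V^r_B(T_Nh(x))\le\sum_\pm\Bigl(V_B^r(A_N^\pm h(x))+\sum_{N\sim B}\frac{|A_N^\pm h(x)|}N\Bigr).
\end{equation}
In particular, on one scale and for $r\ge2$,
\begin{equation}\label{e:one}
V^r_{\{k\}}(T_Nh(x))\lesssim[h]_{I_k(x)}.
\end{equation}
The next lemma says that for most $x$ a whole block costs little more than one scale. What matters is that the number $7$ does not depend on $u$.

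\begin{lemma}\label{l:tree}
Let $|h|\le1$, $\tau>0$, $r>2$ and $7\le u<\infty$, and let $J$ be dyadic. For $x\in J$, let $S_{J,\tau}h(x)$ be the supremum of $V_B^r(T_Nh(x))$ over the blocks $B$ such that $I_k(x)\subset J$ and $[h]_{I_k(x)}\le\tau$ for all $k\in B$. Then
\[
\sum_{x\in J}S_{J,\tau}h(x)^u\lesssim_{r,u}\tau^{u-7}|J|.
\]
\end{lemma}

\begin{proof}
By \eqref{e:var} we may assume $\tau\le1/2$. The \emph{tree} of a dyadic interval $I^*$ consists of the dyadic $I\subset I^*$ with $|I|\ge2$ such that $[h]_{I'}\le9\tau$ for all dyadic $I'$ between $I$ and $I^*$, inclusive. Proceeding from long intervals to short, call $I\subset J$ a \emph{top} if $|I|\ge2$, $[h]_I\le\tau$, and $I$ is not in the tree of an earlier top. For each block in the definition of $S_{J,\tau}$, the intervals $I_k(x)$ lie in the tree of one top.

\emph{The tops have total length $O(\tau^{-7}|J|)$.} Let $I\supsetneq I''$ be consecutive tops containing $x$. There is an $I'$ strictly between them with $[h]_{I'}>9\tau$. We claim that for one of the signs,
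\[
|A^\pm_Nh(x)-A^\pm_{|I|}h(x)|>\tau^2\quad\text{for some }\tau^2|I'|\le N\le2|I'|.
\]
Suppose not. Let $\tilde h$ equal $A^+_{|I|}h(x)$ to the left of $x$, $A^-_{|I|}h(x)$ to the right, and $h(x)$ at $x$. The two averages are at most $\tau$ in size, and $|h(x)|\le\tau|I''|$. So $[\tilde h]_{I'}\le4\tau$. The sum of $h-\tilde h$ over a subinterval of $3I'$ with endpoint $x$ is at most $2\tau^2|I'|$, so $\langle h-\tilde h\rangle_{I'}\le4\tau^2$. By \eqref{e:sizes}, $[h-\tilde h]_{I'}<5\tau$, a contradiction.

Thus each consecutive pair of tops gives a jump of size $\tau^2$ in the window $\tau^2|I''|\le N\le|I|$. These windows have overlap $O(\log1/\tau)$. The number of tops containing $x$ is therefore $\lesssim1+\tau^{-7}\sum_\pm V^3(A^\pm_N(h\one_{3J})(x))^3$. Sum over $x\in J$ and use \eqref{e:var}.

\emph{One tree.} Fix a top $I^*$. For $x\in I^*$, let $B^*$ be the block of those $k$ for which $I_k(x)$ is in the tree. It remains to prove
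\begin{equation}\label{e:tree}
\sum_{x\in I^*}V^r_{B^*}(T_Nh(x))^u\lesssim\tau^u|I^*|.
\end{equation}
Let $\mathcal T$ consist of the members of the tree and their two dyadic neighbors of equal length. It is closed under passing to parents, up to length $|I^*|$. Let $\mathcal W$ be the partition of $3I^*$ into maximal dyadic intervals of length less than $|I^*|$ that are not in $\mathcal T$. On $3I^*$ write $h=h_0+h_1$, where $h_0$ is the average of $h$ on each $U\in\mathcal W$. Each $U\in\mathcal W$ lies in $3I$ for some $I$ in the tree with $|I|=2|U|$. So $|h_0|\lesssim\tau$, and \eqref{e:var} gives \eqref{e:tree} for $h_0$.

For the same reason, on each $U\in\mathcal W$ the primitive $\beta(t)=\sum_{t'\le t}h_1(t')$ has supremum and $2$-variation $O(\tau|U|)$. If $N\sim B^*$ and $U\in\mathcal W$ contains $x$ or $x\pm N$, then $|U|\le N$. Now $A_N^-h_1(x)=(\beta(x+N)-\beta(x))/N$. The term $\beta(x)/N$ contributes $O(\tau)$ to the right side of \eqref{e:abel}. On the set of $N\sim B^*$ with $x+N\in U$, the sequence $\beta(x+N)/N$ has supremum and $2$-variation $O(\tau\M\one_U(x))$, and the sum of $1/N$ is $O(\M\one_U(x))$. The case of $A_N^+$ is symmetric. By \eqref{e:split} and \eqref{e:abel},
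\[
V^r_{B^*}(T_Nh_1(x))\lesssim\tau\Bigl(1+\sum_{U\in\mathcal W}\M\one_U(x)^2\Bigr).
\]
The boundedness of $\M$ on $\ell^{2u}(\ell^2)$ gives \eqref{e:tree}.
\end{proof}

\section{A Key Maximal Inequality}\label{s:key}

In this section $d=1$. The inequality below says that, near $\ell^1$, a weight of density $\sigma$ typically costs little more than $\sigma$. It has an error term, which depends on the intervals used in the supremum.

\begin{theorem}\label{t:key}
For every $\epsilon>0$ there is an $a\in(1,1+\epsilon]$ for which the following holds. Let $I_0$ be dyadic, $0\le f\le1$, $\sum_{3I_0}f\le3\sigma|I_0|$, and $0<\delta\le\sigma\le1$. There are functions $\Phi,\Psi\ge0$ on $I_0$ with
\[
\E_{I_0}\Phi\lesssim_\epsilon\delta^{-\epsilon}\sigma,\qquad\E_{I_0}\Psi\lesssim_\epsilon\delta,
\]
such that for all $x\in I_0$, all finite $G,E\subset\Z$, and all families $\mathcal Q$ of dyadic intervals of length at most $|I_0|$,
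\begin{equation}\label{e:key}
\sum_{y\in E}\ \sup_{Q\in\mathcal Q}\one_Q(y)A^x_{|Q|}\one_G(y)\le\Phi(x)|G|^{1/a}|E|^{1/a'}+\Psi(x)\sum_{Q\in\mathcal Q}|Q|.
\end{equation}
\end{theorem}

\subsection{Proof Overview}
One class of sequences supplies both the tests and the majorants.

\begin{definition}
A \emph{correlation sequence} is one of the form
\[
b(t)=\E_{z\in Z}\,\phi(z+tz_0)\psi(z),\qquad t\in\Z,
\]
where $Z$ is a finite abelian group, $z_0\in Z$, and $\phi,\psi:Z\to[0,1]$.
\end{definition}

This class is closed under translations. It is closed under products, as one sees by taking products of groups. We first show that its members are good weights. Next we remove from $f$ the parts that are dense on some correlation sequence, starting with the highest density. A part removed at one level can then be only slightly denser on any product with a further correlation sequence. That is the domination we need.

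\subsection{Correlation Sequences as Weights}
For $a>1$, let $\Lambda_nb(x)$ be the norm on $\ell^a(\Z)$ of the operator
\[
g\mapsto\sup_{1\le N\le n}\frac1N\sum_{|m|\le N}b(x+m)\,|g(y+m)|.
\]

\begin{lemma}\label{l:corr}
If $b$ is a correlation sequence and $J$ is an interval with $|J|\ge n$, then
\[
\E_{x\in J}\Lambda_nb(x)\lesssim_a\bigl(\E_{9J}\,b\bigr)^{1/a^2}.
\]
\end{lemma}

\begin{proof}
Put $\psi_z(t)=\psi(z-tz_0)$, so that $b(x+m)=\E_z\,\phi(z+mz_0)\psi_z(x)$. Let $\M_n$ act on $Z\times\Z$ along the orbits of translation by $(z_0,1)$. Our operator is at most a constant times $\E_z\,\psi_z(x)\M_n(\phi\otimes g)(z,y)$. By Jensen's inequality, the $a$th power of its $\ell^a$ norm is at most a constant times
\[
\E_z\sum_y\M_n(\phi\otimes g)(z,y)^a\,\psi_z(x).
\]
Apply \eqref{e:FS} on each orbit. The weight does not depend on $y$, and $\phi^a\le\phi$, so
\[
\Lambda_nb(x)^a\lesssim\E_z\,\phi(z)\,\M_{4n}\psi_z(x).
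\]
By Jensen's inequality again, and the maximal theorem on $\ell^a$,
\[
\bigl(\E_{x\in J}\Lambda_nb(x)\bigr)^{a^2}\lesssim\E_z\,\phi(z)\,\E_{x\in J}\,\M_{4n}\psi_z(x)^a\lesssim\E_z\,\phi(z)\,\E_{9J}\psi_z=\E_{9J}\,b.\qedhere
\]
\end{proof}

\subsection{Selecting the Majorants}
Fix an integer $\nu\ge2/\epsilon$. Then fix $a\in(1,1+\epsilon]$ with $\nu(1-a^{-2})\le\epsilon/2$. For $0\le j\le\nu$ put
\[
\alpha_j=\delta^{j/\nu},\qquad\delta_j=\delta^{\nu+1-j},\qquad L_j=27^j .
\]
In the rest of this section $I$ and $J$ are dyadic subintervals of $3I_0$ of length at most $|I_0|$. We construct finite lists $\mathcal S_1,\dots,\mathcal S_\nu$ of pairs $(J,b)$, where $b$ is a correlation sequence. They determine the functions
\[
f_{0,I}=f,\qquad f_{j,I}=f_{j-1,I}\prod_{(J,b)\in\mathcal S_j,\ J\supset I}(1-b).
\]
We require that for all $I$ and all correlation sequences $b$,
\begin{equation}\label{e:spread}
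\sum_If_{j,I}\,b\le\alpha_j\sum_{L_jI}b+\delta_j|I|.
\end{equation}

For $j=0$ this is trivial. Suppose the earlier lists are complete, and start with $\mathcal S_j$ empty. Go through the intervals $I$ from long to short. As long as some $b$ violates \eqref{e:spread}, add $(I,b)$ to $\mathcal S_j$. This lowers $\sum_If_{j,I}$ by the left side of \eqref{e:spread}, so the process stops. Later additions do not change $f_{j,I}$. Passing from $I$ to its children can only lower the function, so the total mass removed is at most $\sum_{3I_0}f$. Hence
\begin{equation}\label{e:mass}
\sum_{(J,b)\in\mathcal S_j}\Bigl(\alpha_j\sum_{L_jJ}b+\delta_j|J|\Bigr)\le3\sigma|I_0|.
\end{equation}
Moreover, each selected pair has $\sum_Jb\ge\delta_j|J|\ge\delta^\nu|J|$.

Observe that $f_{j-1,I}-f_{j,I}\le f_{j-1,I}\sum b$, the sum being over $(J,b)\in\mathcal S_j$ with $J\supset I$. Let $w$ be any correlation sequence. Apply \eqref{e:spread} at level $j-1$ to the products $bw$, and at level $\nu$ to $w$. We get
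\begin{equation}\label{e:dom}
\sum_Ifw\le\delta\sum_{L_\nu I}w+\delta|I|+\sum_{j=1}^\nu\sum_{\substack{(J,b)\in\mathcal S_j\\ J\supset I}}\Bigl(\alpha_{j-1}\sum_{L_{j-1}I}bw+\delta_{j-1}|I|\Bigr).
\end{equation}

\subsection{Proof of Theorem \ref{t:key}}
With $C$ a large constant depending on $\epsilon$, define
\begin{align*}
\Phi&=C\delta+C\sum_{j=1}^\nu\sum_{(J,b)\in\mathcal S_j}\alpha_{j-1}\one_{3J}\,\Lambda_{2L_{j-1}|J|}b,\\
\Psi&=C\delta+C\sum_{j=1}^\nu\sum_{(J,b)\in\mathcal S_j}\delta_{j-1}\one_{3J}.
\end{align*}
Apply Lemma \ref{l:corr} on $3L_{j-1}J$. By the lower bound on $\sum_Jb$,
\[
\sum_{3J}\Lambda_{2L_{j-1}|J|}b\lesssim\delta^{-\nu(1-a^{-2})}\sum_{L_jJ}b\le\delta^{-\epsilon/2}\sum_{L_jJ}b .
\]
We have $\alpha_{j-1}\le\delta^{-\epsilon/2}\alpha_j$ and $\delta_{j-1}=\delta\,\delta_j$. So \eqref{e:mass} gives the stated bounds on the means of $\Phi$ and $\Psi$.

Now fix $x,G,E,\mathcal Q$. For suitable disjoint sets $E_Q\subset E\cap Q$, the left side of \eqref{e:key} equals
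\[
\sum_{Q\in\mathcal Q}\frac1{|Q|}\sum_{t=x-|Q|}^{x-1}f(t)w_Q(t),\qquad w_Q(t)=\sum_{y\in E_Q}\one_G(y+t-x).
\]
The range of $t$ is covered by at most two dyadic intervals $I$ with $|I|=|Q|$ and $x\in3I$. For $t\in L_jI$ we have $|t-x|\le2L_j|Q|$. Identify the interval $5L_\nu Q$ with a cyclic group. Then $w_Q/(5L_\nu|Q|)$ agrees on $L_\nu I$ with a correlation sequence, and we may apply \eqref{e:dom}.

Sum over $Q$. Only pairs $(J,b)$ with $x\in3J$ occur. The terms $\delta|I|$ and $\delta_{j-1}|I|$ contribute at most $\Psi(x)\sum|Q|$. Because the $E_Q$ are disjoint, the remaining terms attached to one pair $(J,b)\in\mathcal S_j$ add up to a constant times at most
\[
\alpha_{j-1}\sum_{y\in E}\ \sup_{N\le2L_{j-1}|J|}\frac1N\sum_{|m|\le N}b(x+m)\one_G(y+m).
\]
This is at most $\alpha_{j-1}\Lambda_{2L_{j-1}|J|}b(x)\,|G|^{1/a}|E|^{1/a'}$. Likewise, the first term of \eqref{e:dom} contributes $\lesssim\delta\sum_E\M\one_G\lesssim\delta|G|^{1/a}|E|^{1/a'}$. This proves \eqref{e:key}.\qed

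\section{A Multi-Frequency Inequality}\label{s:multi}

From now on $d$ is arbitrary, until \S\ref{s:few}. We show that a variational bound for multipliers passes to the operators, with a small loss, when there are few distinguished frequencies.

\begin{theorem}\label{t:multi}
Let $s>2$ and $\epsilon>0$. There is an $r>2$ for which the following holds. Let $R\ge2$, let $\Theta\subset\TT^d$ with $1\le|\Theta|\le R$, and let $B_0$ be a block. Suppose that the multipliers $Z_N$, $N\sim B_0$, satisfy these conditions for all $\xi,\xi'$:
\begin{enumerate}
\item $V^r(Z_N(\xi))\le1$;
\item $Z_N(\xi)$ is constant in $N$ for $N\rho(\xi,\Theta)\ge R$;
\item $|Z_N(\xi)-Z_N(\xi')|\le RN\rho(\xi-\xi')$ and $|Z_{N+1}(\xi)-Z_N(\xi)|\le R/N$.
\end{enumerate}
Then $\|V^s(Z_N(D)g)\|_2\lesssim R^\epsilon\|g\|_2$.
\end{theorem}

\subsection{Proof Overview}
It suffices to obtain $R^{C\epsilon}$ with $C=C(s)$, for $\epsilon\le1/4$. Choose $2<r\le(2+s)/2$ with $\frac12-\frac1r\le\frac\epsilon4$.

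We use \eqref{e:RM} in two forms. First, let $a_1,\dots,a_n$ be functions in an $L^2$ space, with $n\lesssim R^C$. By H\"older's inequality,
\begin{equation}\label{e:RM1}
\|V^2(a_j)\|_{L^2}\lesssim R^{C\epsilon}\,V^r(a_j;L^2),
\end{equation}
where the variation on the right is taken in the $L^2$ norm. Second, suppose that on one scale $|W_{N+1}-W_N|\lesssim R/N$ and $V^r(W_N(\xi))\le v(\xi)$. The $l$th square function in \eqref{e:RM}, formed with $W_N(\xi)$, is then $\lesssim\min(2^{l\epsilon/4}v,R2^{-l/2})\le R^\epsilon2^{-l\epsilon/4}v^{1-\epsilon}$. So on that scale
\begin{equation}\label{e:RM2}
\|V^2(W_N(D)g)\|_2\lesssim R^\epsilon\|v^{1-\epsilon}\hat g\|_2 .
\end{equation}
Also, the square of the $2$-variation is at most the oscillation times the $1$-variation. Thus (3) gives
\begin{equation}\label{e:close}
V^2_{\{k\}}(Z_N(\xi)-Z_N(\xi'))\lesssim R\,(2^k\rho(\xi-\xi'))^{1/2}.
\end{equation}

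Call $k\in B_0$ \emph{transitional} if $2^k\le R^8$, or if $R^{-8}\le2^k\rho(\theta-\theta')\le R^8$ for some $\theta,\theta'\in\Theta$. Partition $B_0$ into the single transitional scales and the maximal blocks between them, which we call \emph{stable}. There are $O(R^3)$ blocks in all. Put $v_B(\xi)=V^r_B(Z_N(\xi))$, so that $\sum_Bv_B^r\le1$. We will find functions $\tilde v_B\geq v_B$ with $\sum_B\tilde v_B^r\lesssim1$ and
\begin{equation}\label{e:block}
\|V_B^s(Z_N(D)g)\|_2\lesssim R^{C\epsilon}\|\tilde v_B^{1-2\epsilon}\hat g\|_2 .
\end{equation}
By H\"older's inequality $\sum_B\tilde v_B^{2-4\epsilon}\lesssim R^{C\epsilon}$. The theorem then follows from \eqref{e:split}, with \eqref{e:RM1} and Plancherel's theorem applied to the endpoints of the blocks. On a transitional scale, \eqref{e:block} is \eqref{e:RM2} with $\tilde v_B=v_B$.

So let $B=[k_-,k_+]$ be stable, and let $N_-\le N\le N_+$ be its range. For two points of $\Theta$, either $2^{k_+}\rho(\theta-\theta')<R^{-8}$ or $2^{k_-}\rho(\theta-\theta')>R^8$. The first alternative is an equivalence relation. Let $\Theta_B$ be a set of representatives. Choose, independently of $B$, a point $\theta(\xi)\in\Theta$ nearest to $\xi$, and let $\theta_B(\xi)$ be its representative. Define
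\[
\tilde v_B(\xi)=v_B(\xi)+v_B(\theta_B(\xi)).
\]
By \eqref{e:close}, $v_B(\theta_B(\xi))\le v_B(\theta(\xi))+O(R^{-3})$. Hence $\sum_B\tilde v_B^r\lesssim1$.

For $N$ in the scale $k\in B$, and with $\theta=\theta_B(\xi)$, write $Z_N=Z_{N_+}+Y_N+W_N$, where
\[
Y_N(\xi)=\eta_k(\xi-\theta)\bigl(Z_N(\theta)-Z_{N_-}(\theta)+Z_{N_-}(\xi)-Z_{N_+}(\xi)\bigr).
\]
An $N$ belonging to two scales of $B$ is assigned to the lower one.

\subsection{The Error Term}
Put $t=2^k\rho(\xi-\theta)$. If $t\ge3R$, then $W_N(\xi)=0$ by (2). If $t\le1/8$, then
\[
W_N(\xi)=(Z_N-Z_{N_-})(\xi)-(Z_N-Z_{N_-})(\theta),
\]
to which \eqref{e:close} applies on each scale up to $k$. So on the scale $k$, the supremum and the $r$-variation of $W_N(\xi)$ are at most a constant times
\[
u_k(\xi)=\min(\tilde v_B(\xi),Rt^{1/2})\,\one_{t\le3R}.
\]
We have $\sum_ku_k^{2-2\epsilon}\lesssim R^{3\epsilon}\tilde v_B^{2-4\epsilon}$. Apply \eqref{e:RM2} on each scale and sum the squares. This gives \eqref{e:block} for $W_N$.

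\subsection{The Main Term}
Here we adapt Bourgain's argument. For $\theta\in\Theta_B$, let $\hat g_\theta(\zeta)=\hat g(\theta+\zeta)$ when $2^{k_-}\rho(\zeta)\le1$, and $\hat g_\theta(\zeta)=0$ otherwise. For such $\zeta$ we have $\theta_B(\theta+\zeta)=\theta$. Let $\hat g'_\theta(\zeta)=(Z_{N_-}-Z_{N_+})(\theta+\zeta)\hat g_\theta(\zeta)$. Then $Y_N(D)g(y)=\sum_{\theta\in\Theta_B}e(\theta\cdot y)c_{N,\theta}(y)$, where
\[
c_{N,\theta}=(Z_N(\theta)-Z_{N_-}(\theta))\,\eta_k(D)g_\theta+\eta_k(D)g_\theta'.
\]
By \eqref{e:var2},
\begin{equation}\label{e:c}
\sum_\theta\|V^r(c_{N,\theta})\|_2^2\lesssim\|\tilde v_B\hat g\|_2^2 .
\end{equation}

Let $\ell=2^{k_-}R^{-4}$ and $U=\prod_{i\le d}[1,\lceil\ell^i\rceil]$. In the square of the norm to be estimated, replace $y$ by $y+z$ and average over $z\in U$. On the support of $\hat g_\theta$ we have $|e(z\cdot\zeta)-1|\lesssim R^{-4}$. Thus $c_{N,\theta}(\cdot+z)-c_{N,\theta}$ satisfies \eqref{e:c} with an extra factor $R^{-8}$. By Cauchy--Schwarz in $\theta$, we may replace $c_{N,\theta}(y+z)$ by $c_{N,\theta}(y)$.

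Now fix $y$. By \eqref{e:c} and Minkowski's inequality, it suffices to show that a sequence $c_N\in\ell^2(\Theta_B)$ with $V^r(c_N)\le1$ satisfies
\begin{equation}\label{e:ent}
\E_{z\in U}V^s\Bigl(\sum_\theta e(\theta\cdot z)c_{N,\theta}\Bigr)^2\lesssim R^{C\epsilon}.
\end{equation}
For distinct $\theta,\theta'\in\Theta_B$ we have $|\E_{z\in U}e((\theta-\theta')\cdot z)|\le R^{-4}$. So the map $c\mapsto\sum_\theta e(\theta\cdot z)c_\theta$ has norm $O(1)$ from $\ell^2$ to $L^2(U)$ with normalized measure. Its norm into $L^\infty$ is at most $R^{1/2}$.

Choose $n=R^{C(s)}$ with $R^{1/2}n^{1/s-1/r}\le1$. Cut the range of $N$ greedily into intervals on which $V^r(c_N)\le n^{-1/r}$. There are at most $n+1$ of them. Apply \eqref{e:split}. The left endpoints are handled by \eqref{e:RM1}, and the other term is $O(R^{1/2}n^{1/s-1/r})$. This proves \eqref{e:ent}, and Theorem \ref{t:multi}.\qed

\section{Some Approximations}\label{s:approx}

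We now describe the multipliers \eqref{e:M}, in the setting of \S\ref{s:loc}. In the circle method, the distinguished frequencies are rationals. Here they are rational translates of frequencies selected from $f$. Extend $M_N$ to real $N\ge1$ by linear interpolation. From here on, exponents written $C$ or $C_1$ depend only on $d$.

\begin{theorem}\label{t:approx}
Let $r>2$, $0<\epsilon\le1/6$ and $R_0\ge2\sigma^{-3}$. Let $R$ range over $R_0,2R_0,4R_0,\dots$. There is a set $\Omega\subset I_0$ with $|\Omega|\lesssim|I_0|/R_0$, and for each $x\in I_0\setminus\Omega$ there are increasing sets $\Theta_R\subset\TT^d$ with $1\le|\Theta_R|\le R^C$, such that the following holds. Put
\[
n_R(\xi)=R^{C_1+1}/\rho(\xi,\Theta_R)\in[R,\infty].
\]
Then for all $\xi$ and $R$,
\begin{gather}
V^r_{B(x)}(M_N(\xi))\lesssim\sigma R_0^\epsilon,\label{e:a}\\
V^r(M_N(\xi):n_R(\xi)\le N\le2^K)\lesssim R^{-1/3}.\label{e:b}
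\end{gather}
For the averages, also $|M_N(\xi)|\le2/R$ in the range of \eqref{e:b}.
\end{theorem}

The frequencies, and the constant $C_1$, come from the next lemma. For a real polynomial $P$ of degree at most $d$, let $\theta_x(P)$ be the $\theta\in\TT^d$ obtained by writing $P(t)=P(x)-\theta\cdot\gamma(x-t)$. Thus $e(P)$ is a constant multiple of $w_{x,\theta_x(P)}$.

\begin{lemma}\label{l:select}
For $R\ge2$ there are a set $\Omega_R\subset I_0$ with $|\Omega_R|\le|I_0|/R$, and a family $\mathcal D_R$ of pairs $(J,P)$, with $J\subset I_0$ dyadic and $\sum_{\mathcal D_R}\one_J\le R^C$, having this property. If $x\in I_0\setminus\Omega_R$, $k\le K$ and $\langle fw_{x,\xi}\rangle_{I_k(x)}\ge1/R$, then
\begin{equation}\label{e:near}
2^k\rho(\xi-\theta_x(P))\le R^{C_1}\quad\text{for some }(J,P)\in\mathcal D_R\text{ with }J\supset I_k(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=1/(12R)$, and start with $h=f\one_{3I_0}$. Go through the dyadic $U\subset3I_0$ with $|U|\le|I_0|$, from long to short. As long as some $P$ has $|\sum_Uh\,e(P)|>\lambda|U|$, record $(U,P)$ and subtract $c\,e(-P)\one_U$ from $h$. Here $c$ has modulus $\lambda$ and the argument of the sum. Each step lowers $\|h\|_2^2$ by at least $\lambda^2|U|$. So the recorded intervals have total length $O(R^2|I_0|)$. Moreover, for each $U$ and each $w=w_{x,\xi}$,
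\begin{equation}\label{e:weak}
\Bigl|\sum_Ufw\Bigr|\le\lambda|U|+\lambda\sum_{\substack{(U',P)\text{ recorded}\\U'\supset U}}\Bigl|\sum_Ue(-P)w\Bigr|.
\end{equation}

For every recorded $(U',P)$, list all pairs $(J,P)$ with $J\subset I_0$ dyadic, $U'\subset3J$ and $|U'|\le|J|\le8R|U'|$. The listed intervals have total length $O(R^3|I_0|)$. Let $\Omega_R$ be the set where their overlap exceeds a large constant times $R^4$. Delete the pairs with $J\subset\Omega_R$. As dyadic intervals are nested, the overlap is now $O(R^4)$ everywhere.

Let $I=I_k(x)$ and $w=w_{x,\xi}$ be as in the statement. Take the largest power of two not exceeding $\max(1,|I|/4R)$. Up to $|I|/2R$ points, the interval realizing $\langle fw\rangle_I$ is a union of dyadic intervals of this length. So one of them, $U\subset3I$, has $|U|\ge|I|/8R$ and $|\sum_Ufw|\ge2\lambda|U|$. Each pair $(U',P)$ in \eqref{e:weak} yields a listed pair $(J,P)$ with $J\supset I$ and $|J|=\max(|I|,|U'|)$. Since $x\notin\Omega_R$, there are $O(R^4)$ of these, and none was deleted. For one of them, $|\sum_Ue(-P)w|\gtrsim R^{-5}|I|$.

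By \eqref{e:weyl}, $\xi-\theta_x(P)$ is within $R^{C_1}2^{-k}$ of a rational point with denominator at most $R^C$. To form $\mathcal D_R$, add to each remaining $P$ all polynomials of degree at most $d$ whose coefficients lie in $[0,1)$ and have a common denominator at most $R^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Taking unions, we may assume that the families $\mathcal D_R$ increase with $R$ and contain $(I_0,0)$. Put $\tau_{R_0}=3\sigma$, and $\tau_R=4R^{-1/2}$ for $R>R_0$. Let $\Omega$ be the union of the $\Omega_R$ and of the sets
\[
\{x\in J:S_{J,\tau_R}(fe(P))(x)>\tau_RR^\epsilon\},\qquad(J,P)\in\mathcal D_R.
\]
By Lemma \ref{l:tree}, the latter sets have total size $\lesssim R^{C+7-\epsilon u}|I_0|$ for each $R$. With $u$ large we get $|\Omega|\lesssim|I_0|/R_0$. For $x\notin\Omega$, let
\[
\Theta_R=\{\theta_x(P):(J,P)\in\mathcal D_R,\ x\in J\}.
\]

Fix $\xi$. Let $k_R$ be the largest $k\in[1,K]$ for which \eqref{e:near} holds, or $0$ if there is none. Then $k_R$ increases with $R$, and is eventually $K$. By Lemma \ref{l:select},
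\begin{equation}\label{e:quiet}
\langle fw_{x,\xi}\rangle_{I_k(x)}<1/R\qquad\text{for }k_R<k\le K.
\end{equation}
Put $B_{R_0}=B(x)\cap[1,k_{R_0}]$, and $B_R=(k_{R/2},k_R]$ for $R>R_0$. We claim that
\begin{equation}\label{e:BR}
V^r_{B_R}(M_N(\xi))\lesssim\tau_RR^\epsilon .
\end{equation}

Assume $B_R$ is not empty. For $k\in B_R$, by \eqref{e:sizes}, the quantity $[fw_{x,\xi}]_{I_k(x)}$ is at most $3\sigma$ if $R=R_0$, and at most $(6/R)^{1/2}$ otherwise. So by \eqref{e:one} we may discard the scales within $C\log R$ of $k_R$. Take $(J,P)$ as in \eqref{e:near} for $k=k_R$, and put $\theta=\theta_x(P)$. Then $[f(w_{x,\xi}-w_{x,\theta})]_{I_k(x)}\lesssim2^k\rho(\xi-\theta)$. If $C$ is large, the left side sums to at most $1/R$ over the remaining scales. On those scales we may therefore replace $\xi$ by $\theta$. Also $[fe(P)]_{I_k(x)}\le\tau_R$ there; for $R=R_0$ this is direct from \eqref{e:Bx}. Since $x\notin\Omega$, \eqref{e:BR} follows.

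If $N\ge n_R(\xi)$ lies in the scale $k$, then $2^k\rho(\xi,\Theta_R)>R^{C_1}$, and so $k>k_R$. Summing \eqref{e:BR} over $2R,4R,\dots$ gives \eqref{e:b}. Summing it over all $R$ gives \eqref{e:a}, because $R_0^{-1/3}\le\sigma$. The last assertion follows from \eqref{e:quiet}.
\end{proof}

\section{Completing the Proofs of Theorems \ref{t:A} and \ref{t:B}}

\subsection{Proof of Theorem \ref{t:B}}\label{s:B}
Let $\epsilon>0$ be small. Take $r$ from Theorem \ref{t:multi}, apply Theorem \ref{t:approx}, and fix $x\in I_0\setminus\Omega$. For $N\le2^K$ we have the finite expansion
\begin{equation}\label{e:chain}
M_N=M_{N\wedge n_{R_0}}+\sum_{R\ge R_0}Z_N^R,\qquad Z^R_N=M_{N\wedge n_{2R}}-M_{N\wedge n_R},
\end{equation}
where $\wedge$ denotes the minimum, and everything is evaluated at $\xi$.

Since $|f|\le1$, we have $|M_N(\xi)-M_N(\xi')|\lesssim N\rho(\xi-\xi')$ and $|M_N-M_{N'}|\lesssim|\log(N/N')|$. Also
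\[
\log(N\wedge n_R(\xi))=\log N-\log_+\bigl(N\rho(\xi,\Theta_R)R^{-C_1-1}\bigr),
\]
and $\log_+$ is Lipschitz. So each term of \eqref{e:chain} satisfies condition (3) of Theorem \ref{t:multi}, with a constant in place of $R$. It satisfies condition (2) with the set $\Theta_{R_0}$ or $\Theta_{2R}$, and a power of $R_0$ or $R$. Divide the terms by the bounds \eqref{e:a} and \eqref{e:b}, and apply that theorem with parameter $O(R^C)$. If $\epsilon$ is small, we obtain
\begin{equation}\label{e:ZR}
\|V^s_{[1,K]}(Z_N^R(D)g)\|_2\lesssim R^{-1/3+C\epsilon}\|g\|_2,
\end{equation}
and altogether $\N_{B(x)}f(x)\lesssim\sigma R_0^{C\epsilon}$.

This holds outside a set of size $O(|I_0|/R_0)$, for every $R_0\ge2\sigma^{-3}$. When $Cp\epsilon<1$, it follows that
\[
\sum_{x\in I_0}\N_{B(x)}f(x)^p\lesssim\sigma^{p-3Cp\epsilon}|I_0|.
\]
For each $p>1$ the exponent exceeds $1$ once $\epsilon$ is small. Lemma \ref{l:loc} gives restricted type $(p,p)$ for all $1<p<\infty$, and Marcinkiewicz interpolation completes the proof.\qed

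\subsection{Few Intervals Suffice}\label{s:few}
Now $d=1$, $T_N=A_N$ and $f=\one_F$. The next lemma controls the error term in Theorem \ref{t:key}.

\begin{lemma}\label{l:few}
Let $R\ge2\sigma^{-3}$. For all $x\in I_0$ outside a set of size $O(|I_0|/R)$, the following holds. For every finite $G\subset\Z$ there are a family $\mathcal Q$ of dyadic intervals of length at most $|I_0|$, and a function $\mathcal E\geq 0$, such that
\begin{gather*}
\sup_{k\in B(x)}A^x_{2^k}\one_G\le\sup_{Q\in\mathcal Q}\one_QA^x_{|Q|}\one_G+\frac1R+2\mathcal E,\\
\sum_{Q\in\mathcal Q}|Q|\lesssim R^C|G|,\qquad\|\mathcal E\|_2\lesssim R^{-1/4}|G|^{1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Use \S\ref{s:B} with $R_0=R$, $s=3$, $r\leq 3$ and $\epsilon$ small, and let $x\notin\Omega$. Write $\Theta=\Theta_R$ and $L=R^{C_1+1}$. The cutoff $\chi_N(\xi)=\eta(N\rho(\xi,\Theta)/8L)$ equals $1$ for $N\le n_R(\xi)$, and $0$ for $N\ge2n_R(\xi)$. By \eqref{e:chain},
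\[
(1-\chi_N)M_N=(M_{N\wedge n_R}-\chi_NM_N)+\sum_{R'\ge R}Z_N^{R'}.
\]
The first term on the right vanishes for $N\le n_R$ and is constant for $N\ge2n_R$. By Theorem \ref{t:approx}, including its last assertion, this term has $r$-variation $O(R^{-1/3})$. So it obeys \eqref{e:ZR} too. All terms vanish at $N=1$, and we conclude that
\begin{equation}\label{e:minor}
\bigl\|\sup_{N\le2^K}|((1-\chi_N)M_N)(D)g|\,\bigr\|_2\lesssim R^{-1/4}\|g\|_2 .
\end{equation}

There are $O(R^C)$ scales $k\in B(x)$ for which $2^k\le10L$, or $1/R\le2^k\|\theta-\theta'\|\le10L$ for some $\theta,\theta'\in\Theta$. For each of them, put into $\mathcal Q$ all $Q$ of length $2^k$ with $|G\cap3Q|\ge|Q|/R$. These have total length at most $3R|G|$. On the other $Q$ of that length, $A^x_{2^k}\one_G\le1/R$.

The remaining scales of $B(x)$ form $O(R^C)$ blocks $B$. As in \S\ref{s:multi}, each has a set of representatives $\Theta_B\subset\Theta$. For $k\in B$ these are more than $10L2^{-k}$ apart, and each point of $\Theta$ is within $2^{-k}/R$ of one of them. Put
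\[
\chi_k'(\xi)=\sum_{\theta\in\Theta_B}\eta(2^k\|\xi-\theta\|/8L).
\]
The difference $\chi_{2^k}-\chi_k'$ is $O(1/R)$, and vanishes unless $2^k\rho(\xi,\Theta)$ is comparable to $L$. So $\sum_k|\chi_{2^k}-\chi_k'|^2\lesssim R^{-2}$. Together with \eqref{e:minor}, this gives one function $\mathcal E$ of the stated size such that, for all $B$ and $k\in B$,
\begin{equation}\label{e:u}
\Bigl|A^x_{2^k}\one_G(y)-\sum_{\theta\in\Theta_B}e(\theta y)u_{k,\theta}(y)\Bigr|\le\mathcal E(y).
\end{equation}
Here $u_{k,\theta}$ is the multiplier $M_{2^k}(\theta+\xi)\eta(2^k\|\xi\|/8L)$ applied to $g_\theta=e(-\theta\,\cdot)\one_G$. From the kernel we see that
\begin{equation}\label{e:lip}
|u_{k,\theta}|\lesssim1,\qquad|u_{k,\theta}(y+1)-u_{k,\theta}(y)|\lesssim L2^{-k}.
\end{equation}

Write $u_{k,\theta}=M_{2^k}(\theta)A_{2^k}g_\theta+\omega_{k,\theta}$. The function $\omega_{k,\theta}$ is bounded, and the multiplier producing it from $g_\theta$ is $\lesssim\min(2^k\|\xi\|,L/(2^k\|\xi\|))$. Hence $\sum_k\|\omega_{k,\theta}\|_3^3\lesssim\sum_k\|\omega_{k,\theta}\|_2^2\lesssim L|G|$. By \eqref{e:var} and \eqref{e:a},
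\begin{equation}\label{e:V3}
\bigl\|\sup_{k\in B}|u_{k,\theta}|+V^3(u_{k,\theta}:k\in B)\bigr\|_3^3\lesssim R^C|G|.
\end{equation}

Fix $B$, and put $\lambda=1/(R|\Theta|)$. Go through the dyadic $Q$ with $|Q|=2^k$, $k\in B$, from long to short, and write $u_{Q,\theta}=u_{k,\theta}$. Let $Q^*$ be the shortest interval containing $Q$ that has already been selected for this block. If there is none, put $u_{Q^*,\theta}=0$. Select $Q$ if $|u_{Q,\theta}-u_{Q^*,\theta}|>\lambda$ at some point of $Q$, for some $\theta$. By \eqref{e:lip}, the difference then exceeds $\lambda/2$ at $\gtrsim\lambda|Q|/L$ points of $Q$. The selected intervals containing a given point form a chain, so \eqref{e:V3} gives
\[
\lambda^4L^{-1}\sum_{Q\text{ selected}}|Q|\lesssim R^C|G|.
\]
Put the selected intervals into $\mathcal Q$. On an interval $Q$ that is not selected, \eqref{e:u} gives $A^x_{|Q|}\one_G\le A^x_{|Q^*|}\one_G+1/R+2\mathcal E$, with the first term absent if there is no $Q^*$.
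\end{proof}

\subsection{Proof of Theorem \ref{t:A}}
Fix $1<q_0<q$ and put $p=q/q_0$. We verify the hypothesis of Lemma \ref{l:loc}. By positivity we may take $f=\one_F$. We may assume $|F\cap3I_0|\le3\sigma|I_0|$, since otherwise every $B(x)$ is empty. Restricting $N$ to the values $2^k$, $k\in B(x)$, costs a factor of $2$.

Let $\kappa(x)$ be the least constant such that, for all finite nonempty $G$ and $E$,
\begin{equation}\label{e:kappa}
\sum_E\sup_{k\in B(x)}A^x_{2^k}\one_G\le\kappa(x)\,|G|\,t^{1/q_0'},\qquad t=|E|/|G|.
\end{equation}
By the maximal theorem $\kappa\lesssim1$. We claim that for every $\epsilon_0>0$,
\begin{equation}\label{e:claim}
\E_{I_0}\kappa\lesssim\sigma^{1-\epsilon_0}.
\end{equation}

By \eqref{e:Bx}, the supremum in \eqref{e:kappa} is at most $3\sigma$. So the pairs $G,E$ with $t\le1$ need only the constant $3\sigma$. The maximal theorem also bounds the left side of \eqref{e:kappa} by $O(|G|t^{1/(2q_0')})$. So the pairs with $t\ge t_0:=\sigma^{-2q_0'}$ need only the constant $O(\sigma)$.

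For $1\le t\le t_0$, apply Lemma \ref{l:few} with $R=2(t_0/\sigma)^4$. Its exceptional set contributes $O(\sigma)$ to \eqref{e:claim}. The terms $1/R$ and $\mathcal E$ contribute $O(\sigma|G|)$ to the left side of \eqref{e:kappa}. To the supremum over $\mathcal Q$ we apply Theorem \ref{t:key}, with $\epsilon\le q_0-1$ and $\delta=\sigma R^{-C}$, where $C$ is the exponent in Lemma \ref{l:few}. Since $a\le q_0$ and $t\ge1$, outside the exceptional set we get
\[
\kappa(x)\lesssim\sigma+\Phi(x)+R^C\Psi(x).
\]
The right side has mean $O(\delta^{-\epsilon}\sigma)$. Now $\delta$ is a constant times a power of $\sigma$, and that power depends only on $q_0$. Taking $\epsilon$ small proves \eqref{e:claim}.

For fixed $x$, interpolate the restricted weak type bound \eqref{e:kappa} with the $\ell^\infty$ bound $3\sigma$. This gives $\N_{B(x)}f(x)\lesssim\kappa(x)^{1/p}\sigma^{1-1/p}$ for the norm on $\ell^q$. Therefore
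\[
\sum_{x\in I_0}\N_{B(x)}f(x)^p\lesssim\sigma^{p-\epsilon_0}|I_0|.
\]
Choose $\epsilon_0<p-1$. By Lemma \ref{l:loc}, $\N$ is of restricted type $(p,p)$. As $q_0$ varies, this covers all $1<p<q$. Finally, $\N$ is bounded on $\ell^\infty$ by the maximal theorem on $\ell^q$. Interpolation gives Theorem \ref{t:A} for all $1<p<\infty$.\qed

\end{document}
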